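\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\it Proof. }}

\begin{document}

\title{Singularity exponents, Monge-Amp\`ere masses and Saito's distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log canonical threshold of an isolated hypersurface singularity $f$ in $\C^n$ is determined by the first of its $\mu$ spectral numbers, where $\mu$ is the Monge-Amp\`ere mass of $\log|df|$. We prove that the whole spectrum is dominated, in the convex order, by K.~Saito's continuous distribution, the law of a sum of $n$ independent uniform variables. A weighted form of the inequality is an equality for all quasi-homogeneous germs. It implies a sharp bound for the variance of the spectrum, a criterion for convergence to Saito's distribution, and the strong spectral genus conjecture of Eriksson and Freixas i Montplet. The proof uses a Frobenius map on the Brieskorn lattice.
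\end{abstract}

\maketitle

\section{Notation and main results}

We work near $0\in\C^n$, $n\geq2$, with $d^c$ scaled so that $(dd^c\log|z|)^n=\delta_0$. For a plurisubharmonic germ $\varphi$, write $c(\varphi)$ for its log canonical threshold and $\mathcal I(\varphi)$ for its multiplier ideal at $0$. If $\varphi$ has an isolated pole, $e_k(\varphi)$ is the Lelong number of $(dd^c\varphi)^k$. The estimate $c(\varphi)\geq n\,e_n(\varphi)^{-1/n}$ of \cite{FEM04}, \cite{ACKHZ09}, and its refinements in \cite{DH14}, \cite{Hie18}, control the first singularity exponent by Monge-Amp\`ere masses. For hypersurfaces, we shall control all the exponents together.

Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point. Its Milnor number is the mass
$$\mu=e_n(\log|df|).$$
Its spectrum (\cite{Ste77}, \cite{Var82}; see Section 2) consists of rational numbers
$$0<\alpha_1\leq\dots\leq\alpha_\mu<n,$$
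placed symmetrically about $n/2$. One has $c(\log|f|)=\min(1,\alpha_1)$, and for $0<r<1$ the colength of $\mathcal I(r\log|f|)$ is the number of $\alpha_j\leq r$ (see \cite{Bud03}).

\hd{Definition 1.1.} We set
$$F_f(r)=\frac{\#\{j:\alpha_j\leq r\}}{\mu},\qquad F_n(r)=\operatorname{Vol}\{x\in[0,1]^n:x_1+\dots+x_n\leq r\},$$
$$\Var(f)=\frac1\mu\sum_j\Big(\alpha_j-\frac n2\Big)^2,\qquad \widetilde p_g(f)=\sum_j(1-\alpha_j)_+,$$
where $s_+=\max(s,0)$. The {\L}ojasiewicz exponent $L$ is the least number such that $|df|\geq c|z|^L$ near $0$ for some $c>0$.

A weight $w\in(0,+\infty)^n$ is {\it admissible} if there is a constant $C$ such that
$$\int_{\Gamma_t}z^\beta\,\frac{dz}{df}=O\big(t^{\langle w,\beta\rangle-C}\big),\qquad t\to0^+,$$
for every $\beta\in\mathbb N^n$ and every flat family of vanishing cycles $\Gamma_t\subset\{f=t\}$.

\medskip

K.~Saito \cite{Sai83} found that $F_n$ is the limit of $F_f$ for quasi-homogeneous germs whose weights tend to $0$. He asked to what extent $F_n$ bounds $F_f$ for an arbitrary germ, and for which sequences of germs $F_f$ tends to $F_n$. The convergence is proved in \cite{AS22} for dilations of a Newton diagram.

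The inequality $F_f(r)\leq F_n(r)$ cannot hold for all $r<n/2$: it fails for the cusp at $r=5/6$. For $r=1$ and $n\geq3$, Saito's question is Durfee's inequality \cite{Dur78} for the geometric genus; see \cite{YZ06}, \cite{KeN17}, \cite{KoN17}, \cite{Eno17}. Higher versions are conjectured in \cite{EF26}. Eriksson and Freixas i Montplet \cite{EF24} also conjectured that the spectral genus $\widetilde p_g(f)$ is at most $(\mu-1)/(n+1)!$. They proved this for homogeneous germs, for quasi-homogeneous or irreducible curves, and for generic germs with large Newton diagrams. For the spectrum as a whole, Hertling \cite{Her01} proposed the bound $\Var(f)\leq(\alpha_\mu-\alpha_1)/12$. A counterexample has recently appeared in \cite{CH26}; see also \cite{GV26} for further work on the variance.

We show that Saito's distribution bounds the spectrum of every germ, once both are tested against convex functions.

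\hd{Theorem 1.2.} {\it For every convex function $\chi:\mathbb R\to\mathbb R$,
$$\frac1\mu\sum_{j=1}^\mu\chi(\alpha_j)\leq\int_{[0,1]^n}\chi(x_1+\dots+x_n)\,dx.$$
In particular $\int_0^rF_f(s)\,ds\leq\int_0^rF_n(s)\,ds$ for all $r\geq0$.}

\medskip

This is optimal for each $\chi$, as the germs $z_1^d+\dots+z_n^d$ show when $d\to\infty$. It is the limiting case $w\to0$ of our main theorem.

\hd{Theorem 1.3.} {\it Let $w$ be an admissible weight, or let $w_1=\dots=w_n=\frac1{L+1}$. Then for every convex function $\chi:\mathbb R\to\mathbb R$,
\begin{equation}\label{main}
\frac1\mu\sum_{j=1}^\mu\int_{[0,1]^n}\chi\big(\alpha_j-\langle w,x\rangle\big)\,dx\leq\int_{[0,1]^n}\chi\Big(\sum_{i=1}^n(1-w_i)x_i\Big)\,dx.
\end{equation}
If $f$ is quasi-homogeneous of degree $1$ for a weight $w$, then $w$ is admissible and equality holds for all $\chi$.}

\hd{Corollary 1.4.} {\it The following hold for every $f$.

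{\rm i)} $\displaystyle\widetilde p_g(f)\leq\frac{\mu-1}{(n+1)!}$.

{\rm ii)} $\displaystyle\Var(f)\leq\frac n{12}\cdot\frac{L-1}{L+1}$, with equality if and only if the initial homogeneous form of $f$ has an isolated critical point.

{\rm iii)} $F_f(r)\leq(1+\frac1n)^nF_n(r)$ for all $r$.

{\rm iv)} $\displaystyle\sup_r|F_f(r)-F_n(r)|^3\leq3\Big(\frac n{12}-\Var(f)\Big)$. Hence the spectra of a sequence of germs converge to Saito's distribution if and only if their variances tend to $n/12$.}

\hd{Remark 1.5.} i) By Corollary 1.4 iii), Saito's pointwise inequality holds at every $r$ and in every dimension up to a factor smaller than $e$. We do not remove this factor at the values of $r$ where it is conjectured to be unnecessary.

ii) Taking $\chi(s)=e^{-\lambda s}$ in Theorem 1.2 gives $F_f(\frac n2-s)\leq e^{-6s^2/n}$ for $s\geq0$. So most of the spectrum always lies within $O(\sqrt n)$ of its centre. Comparing supports in \eqref{main} gives $\alpha_1\geq\sum w_i$. For $\alpha_1$ alone, bounds by {\L}ojasiewicz exponents go back to \cite{Loe84}, and \cite{DM23} gives a better bound than $n/(L+1)$.

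iii) Several ideas in the proof come from $p$-adic cohomology. The Frobenius map is a local, truncated version of Dwork's \cite{Dwo62}. Its reduction modulo $p$ is the twisted inverse Cartier operator, as in \cite{OV07}. Lemmas 2.5 and 2.6 are a finite form of the transfer principle of Dwork and Christol (see \cite{DGS94}). The count in Section 3.3 is the classical comparison between the splitting type of a bundle on $\mathbb P^1$ and the elementary divisors of its transition matrix, in the spirit of Mazur's inequality \cite{Maz72}. The forms of these ideas that we need are proved below.

\section{Some lemmas}

We first recall the Brieskorn lattice. Put $\partial_i=\partial/\partial z_i$, $f_i=\partial_if$, $J=(f_1,\dots,f_n)$ and $\m=(z_1,\dots,z_n)$. With a new variable $u$, define
$$\nabla_i=u\partial_i-f_i,\qquad D_i=u^{-1}\nabla_i,\qquad\theta=u\partial_u+u^{-1}f.$$
The operators $D_1,\dots,D_n,\theta$ commute. If $f$ is defined over a ring $\Lambda$, let
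$$H_\Lambda=\Lambda[[z,u]]\Big/\sum_i\nabla_i\Lambda[[z,u]],\qquad G_\Lambda=H_\Lambda[u^{-1}].$$
Then $\theta$ acts on $G_\Lambda$. Writing $[g]$ for the class of $g$, we have
\begin{equation}\label{parts}
[g\,D_ih]=-[(\partial_ig)h].
\end{equation}
Throughout, $\Lambda((u))$ means $\Lambda[[u]][u^{-1}]$, and $\ord\xi=\sup\{k:\xi\in u^kH_\Lambda\}$.

The module $H_\C$ is the completed Brieskorn lattice, with $u=\partial_t^{-1}$ and $\theta=\partial_tt$. We use the following standard facts (\cite{Var82}, \cite{SS85}; see also \cite{Kul98}, \cite{Her02}).

\smallskip
(a) $H_\C$ is free of rank $\mu$ over $\C[[u]]$. For some integer $N\geq1$, the space $G_\C$ has a decreasing filtration by $\theta$-stable $\C[[u]]$-lattices $V^\gamma$, $\gamma\in\frac1N\Z$, such that $uV^\gamma=V^{\gamma+1}$ and
\begin{equation}\label{nilp}
(\theta-\gamma)^\mu V^\gamma\subset V^{\gamma+1/N}.
\end{equation}

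(b) The $\alpha_j$ are the jumps, with multiplicity, of the induced filtration on $H_\C/uH_\C=\C[[z]]/J$.

(c) For a holomorphic germ $g$, one has $[g]\in V^\gamma$ if and only if all the periods $\int_{\Gamma_t}g\,dz/df$ are $O(t^{\gamma-1-\varepsilon})$ for every $\varepsilon>0$.
\smallskip

Two ultrametric norms on a finite-dimensional space over $\C((u))$ have a common orthogonal basis. So by (b), $H_\C$ has a basis $\eta_1,\dots,\eta_\mu$ such that, for $\Lambda=\C$,
\begin{equation}\label{V}
V^\gamma=\bigoplus_j\Lambda[[u]]\,u^{\lceil\gamma-\alpha_j\rceil}\eta_j.
\end{equation}
In particular $V^n\subset H_\C\subset V^0$, and $\ord\geq\gamma-n$ on $V^\gamma$. Adding elements of $u^nH_\C$ to the $\eta_j$ preserves \eqref{V}. We may therefore take $\eta_j=[h_j]$ with polynomials $h_j(z,u)$. By (c), a weight $w$ is admissible if and only if, for some $C\geq0$,
\begin{equation}\label{adm}
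\ord[z^\beta]\geq\langle w,\beta\rangle-C\qquad\text{for all }\beta\in\mathbb N^n.
\end{equation}

For the rest of this section, $f$ is a polynomial. The first lemma supplies admissible weights.

\hd{Lemma 2.1.} {\it For every rational $q>L+1$, the weight $(1/q,\dots,1/q)$ is admissible.}

\pf Let $\Sigma$ be the set of small $z\neq0$ at which $(\overline{f_1},\dots,\overline{f_n})$ is a complex multiple of $z$. These are the critical points of $|z|^2$ on the fibres of $f$. Along a real analytic arc $z(s)$ in $\Sigma$ tending to $0$, the vectors $z$ and $z'$ are asymptotically parallel. Hence $|(f\circ z)'|$ is comparable to $|df|\,|z'|$, and $|f|$ is comparable to $|df|\,|z|\geq c|z|^{L+1}$. By the curve selection lemma, $|f|>|z|^q$ on $\Sigma$ near $0$.

For small $t>0$, the Milnor fibre therefore deformation retracts onto
$$Z_t=\{f=t,\ |z|^q\leq t\}.$$
By Hardt's triviality theorem \cite[Section 9.3]{BCR98}, each flat family of vanishing cycles is represented by a semialgebraic family of cycles in $Z_t$. Their volumes are bounded, by the Cauchy-Crofton formula. On $Z_t$ we have $|z^\beta|\leq t^{|\beta|/q}$. Also $t=O(|z|)$ there, so $|df|^{-1}=O(t^{-L})$. The periods of $z^\beta dz/df$ are thus $O(t^{|\beta|/q-L})$. \qed

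\medskip

Next we move these data to $p$-adic coefficients.

\hd{Lemma 2.2.} {\it There are a finitely generated ring $A\subset\C$, over which $f$ and the $h_j$ are defined, and homomorphisms $A\to\Z_p$ for infinitely many odd primes $p\nmid N$, with the following properties for $\Lambda=\Z_p$ and $\Lambda=\F_p$.

{\rm i)} $\m^\mu\subset J$ in $\Lambda[[z]]$, and the $h_j(z,0)$ form a $\Lambda$-basis of $\Lambda[[z]]/J$.

{\rm ii)} The classes $\eta_j=[h_j]$ form a $\Lambda[[u]]$-basis of $H_\Lambda$.

{\rm iii)} The modules $V^\gamma$ defined by \eqref{V} are $\theta$-stable and satisfy \eqref{nilp}. If \eqref{adm} holds over $\C$, it holds over $\Lambda$ with the same constant.}

\pf In $\C[z]$ we have $\m^\mu\subset J+\m^{\mu+1}$, and the $h_j(z,0)$ span $\C[z]/(J+\m^\mu)$. These facts amount to finitely many polynomial identities. Let $A$ be generated by their coefficients, those of $f$ and the $h_j$, and $1/N$. Nakayama's lemma gives $\m^\mu\subset J$ in $A[[z]]$. The $h_j(z,0)$ span $A[[z]]/J$, and they are independent because $A\subset\C$. By Cassels' theorem \cite{Cas76}, a finitely generated subring of $\C$ embeds in $\Z_p$ for infinitely many $p$. Base change gives i).

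By i), the $f_i$ form a regular sequence in $\Lambda[[z]]$. The Koszul complex of the $\nabla_i$ reduces modulo $u$ to that of the $-f_i$. The long exact sequence for multiplication by $u$ then shows that $H_\Lambda$ has no $u$-torsion. Every $g\in\Lambda[[z,u]]$ can be written as
$$g=\sum_jc_jh_j+\sum_i\nabla_ig_i+ug',\qquad c_j\in\Lambda.$$
Iterating, we see that the $\eta_j$ generate $H_\Lambda$. A nontrivial relation among them, divided by a power of $u$ and reduced modulo $u$, would contradict i). This proves ii).

The same division can be carried out over $A$. So the coordinates of $[z^\beta]$ and of $\theta\eta_j$ in the basis $(\eta_j)$ lie in $A((u))$, and their images are the coordinates over $\Lambda$. The properties in iii) are polynomial identities in the coefficients of these series, so they pass from $\C$ to $\Lambda$. \qed

\medskip

From now on $p$ is one of these primes, and $H,G$ without subscript are taken over $\Z_p$. We put $\kappa=\mu n+1$, $I=\{0,\dots,p-1\}^n$ and
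$$W=\F_p[[z]]/(f_1^p,\dots,f_n^p).$$
Since $f_i^p=f_i(z_1^p,\dots,z_n^p)$ over $\F_p$, the elements $z^\delta h_j(z^p,0)$, $\delta\in I$, form a basis of $W$. Thus $\dim W=\mu p^n$. The elements $f_1^{\delta_1}\cdots f_n^{\delta_n}h_j(z,0)$, $\delta\in I$, span $W$, so they form a second basis.

\hd{Lemma 2.3.} {\it The class map over $\F_p$ factors through a surjection $W((u))\to G_{\F_p}$. Over $\Z_p$, for every integer $M\geq1$, the class of any element of $\m^{\kappa Mp}\Z_p[[z,u]]$ lies in $p^MH$.}

\pf In characteristic $p$ we have $\partial_i^p=0$, and Jacobson's formula gives
$$\nabla_i^p=u^p\partial_i^p-f_i^p-u^{p-1}\partial_i^{p}(f)=-f_i^p.$$
This proves the first assertion. It also shows that $\nabla_i^p+f_i^p=pQ_i$ for an operator $Q_i$ on $\Z_p[[z,u]]$, which lowers the order in $z$ by at most $p$. Hence $[f_i^pg]=p[Q_ig]$. Now $\m^{\mu np}\subset J^{np}\subset(f_1^p,\dots,f_n^p)$. An element of $\m^{s+\kappa p}$ is therefore of the form $\sum f_i^pg_i$ with $g_i\in\m^{s+p}$, and its class is $p$ times the class of an element of $\m^s$. Apply this $M$ times. \qed

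\medskip

We now construct the Frobenius map. For $g\in\Z_p[[z,u]]$ put
$$g^*=g(z_1^p,\dots,z_n^p,-pu^p).$$
Define polynomials $E_k(z)$ by
$$\sum_{k\geq0}E_kX^k=\exp\Big(Xf+\frac{X^pf^*}p\Big)=\exp\Big(Xf+\frac{(Xf)^p}p\Big)\exp\Big(X^p\,\frac{f^*-f^p}p\Big).$$
Clearly $E_k\in\m^k$. For $k<p^2$ we have $E_k\in\Z_p[z]$. Indeed, the first factor on the right agrees modulo $X^{p^2}$ with the Artin-Hasse exponential of $Xf$, and $(f^*-f^p)/p\in\Z_p[z]$. Set
$$E=\sum_{k<p^2}E_ku^{-k},\qquad\omega_j=E\,(z_1\cdots z_n)^{p-1}h_j(z^p,0)\in W[u^{-1}].$$

\hd{Lemma 2.4.} {\it Let $M\geq1$ and $p>\kappa M$. The formula
$$\Phi[g]=\big[E\,(z_1\cdots z_n)^{p-1}g^*\big]$$
defines a $\Z_p$-linear map $\Phi:H\to G/p^MG$ with the following properties.

{\rm i)} Every value of $\Phi$ has a representative in $u^{-\kappa Mp}H$.

{\rm ii)} $\Phi(u\xi)=-pu^p\Phi(\xi)$ for $\xi\in H$, and $\theta\Phi(\xi)=p\Phi(\theta\xi)$ for $\xi\in V^n$.

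{\rm iii)} The elements $D^\delta\omega_j$, $\delta\in I$, lie in $W[u^{-1}]$ and form a basis of $W((u))$ over $\F_p((u))$. Moreover $[z^\beta\omega_j]=0$ for $\beta\in I\setminus\{0\}$.

{\rm iv)} $\Phi(\eta_j)$ reduces to $[\omega_j]$ modulo $p$, and the $\Phi(\eta_j)$ generate $G/p^MG$ over $\Z_p((u))$.}

\pf Differentiating the exponential gives
\begin{equation}\label{E}
D_iE\equiv u^{-p}z_i^{p-1}f_i^*E,\qquad\theta E\equiv-u^{-p}f^*E,
\end{equation}
where $f_i^*=(f_i)^*$. The errors are due to the truncation and involve only the $E_k$ with $p^2-p\leq k<p^2$. So they lie in $\m^{p^2-p}\Z_p[z,u^{-1}]$. As $p^2-p\geq\kappa Mp$, Lemma 2.3 shows that all their multiples have zero class modulo $p^M$. Up to such errors, \eqref{E} and $u^*=-pu^p$ give
\begin{align*}
D_i\Big(E\prod_{l\neq i}z_l^{p-1}\,g^*\Big)&\equiv-u^{-p}E\,(z_1\cdots z_n)^{p-1}(\nabla_ig)^*,\\
\theta\big(E\,(z_1\cdots z_n)^{p-1}g^*\big)&\equiv-u^{-p}E\,(z_1\cdots z_n)^{p-1}(u\theta g)^*.
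\end{align*}
The first line shows that $\Phi$ is well defined. The second shows that $\theta\Phi(\xi)=-u^{-p}\Phi(u\theta\xi)$. The first formula in ii) is clear, and the second follows because $\theta V^n\subset V^n\subset H$. For i), Lemma 2.3 allows us to discard the terms of $E$ with $k\geq\kappa Mp$.

In $W((u))$, both $f_i^*$ and the errors in \eqref{E} vanish. Hence $D_i(Eg)=E\,\partial_ig$ there. So $D^\delta\omega_j$ is a nonzero constant times $E\prod_iz_i^{p-1-\delta_i}h_j(z^p,0)$. These elements form a basis, because $E-1$ is nilpotent in $W[u^{-1}]$. If $0<\beta_i<p$, then $z^\beta\omega_j=\beta_i^{-1}D_i(z_iz^\beta\omega_j)$ has zero class. This proves iii).

The first assertion in iv) is clear. By iii), the $[\omega_j]$ span $G_{\F_p}=G/pG$. The second assertion follows, since $p$ is nilpotent on $G/p^MG$. \qed

\medskip

Suppose also that $p>NM$. The numbers $\gamma\in\frac1N\Z\cap[n,n+M)$ are then distinct modulo $p$. By \eqref{nilp} and the Chinese remainder theorem,
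$$V^n/V^{n+M}=\bigoplus_\gamma U_\gamma,\qquad(\theta-\gamma)^\mu U_\gamma=0,$$
and for $\gamma_0\geq n$ the image of $V^{\gamma_0}$ lies in $\bigoplus_{\gamma\geq\gamma_0}U_\gamma$. Since $V^{n+M}\subset u^MH$, the map $\Phi$ vanishes on $V^{n+M}$. By Lemma 2.4 ii),
\begin{equation}\label{eigen}
(\theta-p\gamma)^\mu\,\Phi(U_\gamma)=0\quad\text{in }G/p^MG.
\end{equation}
This suggests that $\Phi$ multiplies the index of the filtration $V$ by $p$. To prove it we must separate eigenvalues of $\theta$ which are congruent modulo $p$. The next lemma does so with a loss of precision that depends only on $n$ and $\mu$.

\hd{Lemma 2.5.} {\it Fix an integer $B\geq1$, and let $p$ be sufficiently large. If $T\in\mathbb Q_p[X]$ has degree at most $Bp$ and $T(\Z_p)\subset\Z_p$, then
$$p^{n+\mu}\,T(\theta)G\subset G.$$}

\pf Such a polynomial is a $\Z_p$-linear combination of the $\binom Xk$ with $k\leq Bp$. So let $P(X)=X(X-1)\cdots(X-k+1)$ and $d=\lfloor k/p\rfloor\leq B$. For $p>B$, the $p$-adic valuation of $k!$ is $d$. We may assume that $d\geq\mu$, and we must show that
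\begin{equation}\label{goal}
P(\theta)(p^nG)\subset p^{d-\mu}G.
\end{equation}

Take $M=B$, and let $y\in G$ represent an element of $\Phi(U_\gamma)$. For each $l\in\Z$, at least $d$ of the linear factors of $P(X+l)$ belong to the ideal $(p,X-p\gamma)$ of $\Z_p[X]$. Therefore
$$P(X+l)\in(p,X-p\gamma)^d\subset\big(p^{d-\mu},(X-p\gamma)^\mu\big).$$
By \eqref{eigen}, $P(\theta)(u^ly)=u^lP(\theta+l)y$ lies in $p^{d-\mu}G$. By $u$-adic continuity, so does $P(\theta)(cy)$ for every $c\in\Z_p((u))$.

Finally, $u^n\eta_j\in V^n$ and $\Phi(u^n\eta_j)=(-p)^nu^{np}\Phi(\eta_j)$. By Lemma 2.4 iv), every element of $p^nG$ is, modulo $p^MG$, a finite sum of such elements $cy$. This gives \eqref{goal}. \qed

\hd{Lemma 2.6.} {\it For $p$ sufficiently large, $[\omega_j]\in V^{p\alpha_j}$ in $G_{\F_p}$. In particular
$$\ord[\omega_j]\geq p\alpha_j-n.$$}

\pf Take $M=2n+2\mu+1$, fix $\gamma\in\frac1N\Z\cap[n,n+M)$, and put $b=p\gamma$. By Lemma 2.4 i), an element of $\Phi(U_\gamma)$ has a representative $y\in V^{-\kappa Mp}$. We claim that
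\begin{equation}\label{claim}
y\in V^b+p^{n+1}G.
\end{equation}

Let $k=N(b+\kappa Mp)$. This is a positive integer of size $O(p)$, so we may assume that $k<p^2$. Put
$$Q(X)=\binom{N(X-b)+k}{k}=\prod_{l=1}^k\Big(1+\frac{N(X-b)}l\Big).$$
Then $Q(\Z_p)\subset\Z_p$, and the roots of $Q$ are the points of $\frac1N\Z\cap[-\kappa Mp,b)$. By \eqref{nilp},
$$Q(\theta)^\mu y\in V^b[1/p].$$
Since $k<p^2$, we have $Q(b+pY)\in1+Y\Z_p[Y]$. So there are $R,S\in\Z_p[Y]$ with $\deg R<\mu$ and
$$R(Y)\,Q(b+pY)^\mu=1+Y^\mu S(Y).$$
Substitute $Y=(X-b)/p$, and set $P(X)=p^\mu R(Y)Q(X)^\mu$ and $T(X)=S(Y)$. Then
$$p^\mu=P(X)-T(X)(X-b)^\mu.$$
We have $P(\Z_p)\subset\Z_p$, because $p^\mu R(Y)\in\Z_p[X]$. We also have $T(\Z_p)\subset\Z_p$. Indeed, at points congruent to $b$ modulo $p$ this follows from $S\in\Z_p[Y]$, and at the other points it follows from the last identity.

The degree of $T$ is $O(p)$, so Lemma 2.5 applies to $T$. Together with \eqref{eigen}, it gives
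$$p^\mu y=P(\theta)y-T(\theta)(\theta-b)^\mu y\in V^b[1/p]+p^{M-n-\mu}G.$$
By \eqref{V}, $G/V^b$ is a free $\Z_p$-module. Dividing by $p^\mu$, we obtain \eqref{claim}.

The image of $u^n\eta_j$ lies in the sum of the $U_\gamma$ with $\gamma\geq n+\alpha_j$. Hence
$$(-p)^nu^{np}\Phi(\eta_j)\in V^{p(n+\alpha_j)}+p^{n+1}G.$$
Using freeness again, we get $\Phi(\eta_j)\in V^{p\alpha_j}+pG$. Now apply Lemma 2.4 iv). \qed

\section{Proof of the main theorem}

\noindent{\bf 3.1. Reduction to a polynomial and an admissible weight.}

By finite determinacy, for every $l$ there are coordinates $z'=z+O(|z|^l)$ in which $f$ is a polynomial. The spectrum and $L$ do not depend on the coordinates.

Suppose that $w$ is admissible in the coordinates $z$, and choose $l$ with $l\min w_i\geq\max w_i$. Then $z'^\beta dz'=g(z)\,dz$, where every monomial of $g$ has weight at least $\langle w,\beta\rangle$. The class map is continuous for the $\m$-adic and $u$-adic topologies, since $\m^\mu\subset J$ and $[f_ih]=u[\partial_ih]$. So \eqref{adm} gives $\ord[g]\geq\langle w,\beta\rangle-C$, and $w$ is admissible in the coordinates $z'$.

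We may thus assume that $f$ is a polynomial. Both sides of \eqref{main} are continuous in $w$. By Lemma 2.1, the case $w_i=1/(L+1)$ follows from the admissible case by letting $q\to L+1$. Theorem 1.2 follows in the same way by letting $q\to\infty$; its last assertion is the case $\chi(s)=(r-s)_+$.

\hd{3.2. Reduction to the functions $\chi(s)=(s-r)_+$.}

The mean of the spectrum is $n/2$, so \eqref{main} is an equality for affine $\chi$. On a compact interval, any convex function on $\mathbb R$ is a uniform limit of functions $a+bs+\sum c_l(s-r_l)_+$ with $c_l\geq0$. It remains to prove \eqref{main} for $\chi(s)=(s-r)_+$, $r\in\mathbb R$.

\hd{3.3. Proof of the inequality in the reduced case.}

Let $p$ be a large prime as in Section 2. We compare two bases of $W((u))$ by means of the function
$$\nu(y)=\min_{\beta\in I}\big(\ord[z^\beta y]-\langle w,\beta\rangle\big),\qquad y\in W((u)).$$
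Put $\mathcal A=W[[u]]$ and $s_\delta=\sum_i(1-w_i)\delta_i$. By \eqref{adm}, $\nu\geq-C$ on $\mathcal A$. We have $\nu(uy)=\nu(y)+1$, and \eqref{parts} gives $\nu(D_iy)\geq\nu(y)-w_i$. Hence
\begin{equation}\label{first}
\nu(\nabla^\delta h_j)\geq s_\delta-C.
\end{equation}
By Lemma 2.4 iii), $\nu(\omega_j)=\ord[\omega_j]$. So Lemma 2.6 gives
\begin{equation}\label{second}
\nu(D^\delta\omega_j)\geq p\alpha_j-\langle w,\delta\rangle-n.
\end{equation}
Let $\mathcal B=\{y:\nu(y)\geq rp\}$. We shall bound the dimension of $\mathcal B/(\mathcal A\cap\mathcal B)$ over $\F_p$ from both sides.

The elements $\nabla^\delta h_j$, $\delta\in I$, form an $\F_p[[u]]$-basis of $\mathcal A$, because they reduce modulo $u$, up to sign, to the second basis of $W$. Consider the $\F_p((u))$-linear map
$$\Psi:W((u))\to(G_{\F_p})^I,\qquad\Psi(y)=\big([z^\beta y]\big)_{\beta\in I}.$$
By \eqref{parts}, the $\beta$-component of $\Psi(\nabla^\delta h_j)$ is $(-u)^{|\delta|}[\partial^\delta(z^\beta)h_j]$. It vanishes unless $\beta_i\geq\delta_i$ for all $i$, and for $\beta=\delta$ it equals $(-u)^{|\delta|}\delta!\,\eta_j$, where $\delta!\neq0$ in $\F_p$. So the matrix of $\Psi$ is triangular, and its determinant has order $\mu\sum_{\delta\in I}|\delta|$. In particular $\Psi$ is bijective, and
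$$\Psi(\mathcal B)=\bigoplus_{\beta\in I}u^{\lceil rp+\langle w,\beta\rangle\rceil}H_{\F_p}.$$
The relative index of two lattices is the order of the determinant of a transition matrix. Thus
\begin{align*}
\dim\frac{\mathcal B}{\mathcal A\cap\mathcal B}-\dim\frac{\mathcal A}{\mathcal A\cap\mathcal B}&=\mu\sum_{\delta\in I}\big(|\delta|-\lceil rp+\langle w,\delta\rangle\rceil\big)\\
&\leq\mu\sum_{\delta\in I}(s_\delta-rp).
\end{align*}
By \eqref{first}, $u^l\nabla^\delta h_j\in\mathcal B$ as soon as $l\geq rp-s_\delta+C$. Therefore
$$\dim\frac{\mathcal A}{\mathcal A\cap\mathcal B}\leq\mu\sum_{\delta\in I}\big((rp-s_\delta)_++C+1\big).$$
Adding the last two inequalities, we obtain
\begin{equation}\label{upper}
\dim\frac{\mathcal B}{\mathcal A\cap\mathcal B}\leq\mu\sum_{\delta\in I}(s_\delta-rp)_++(C+1)\mu p^n.
\end{equation}

For the lower bound, \eqref{second} shows that $\mathcal B$ contains the elements
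$$u^{-l}D^\delta\omega_j,\qquad\delta\in I,\quad1\leq l\leq p\alpha_j-\langle w,\delta\rangle-n-rp.$$
By Lemma 2.4 iii), they are linearly independent over $\F_p$ and lie in $u^{-1}W[u^{-1}]$. This space meets $\mathcal A$ only in $0$. Hence
\begin{equation}\label{lower}
\dim\frac{\mathcal B}{\mathcal A\cap\mathcal B}\geq\sum_{j=1}^\mu\sum_{\delta\in I}\big(p\alpha_j-\langle w,\delta\rangle-rp\big)_+-(n+1)\mu p^n.
\end{equation}

Combine \eqref{upper} and \eqref{lower}, and divide by $\mu p^{n+1}$:
$$\frac1\mu\sum_{j=1}^\mu\frac1{p^n}\sum_{\delta\in I}\Big(\alpha_j-\frac{\langle w,\delta\rangle}p-r\Big)_+\leq\frac1{p^n}\sum_{\delta\in I}\Big(\frac{s_\delta}p-r\Big)_++\frac{C+n+2}p.$$
The sums over $I$ are Riemann sums on $[0,1]^n$, and $C$ does not depend on $p$. Letting $p\to\infty$ proves \eqref{main}.

\hd{3.4. The quasi-homogeneous case.}

If $f=\sum w_iz_if_i$, then $\theta[z^\beta]=\sum_iw_i(\beta_i+1)[z^\beta]$. By \eqref{nilp}, an eigenvector of $\theta$ with eigenvalue $\gamma$ lies in $V^\gamma$. So $w$ is admissible. The classical formulas $\mu=\prod(1/w_i-1)$ and $\sum y^{\alpha_j}=\prod(y^{w_i}-y)/(1-y^{w_i})$ (see \cite{Kul98}) give
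\begin{equation}\label{qh}
\frac1\mu\sum_jy^{\alpha_j}=\prod_{i=1}^n\frac{w_i}{1-w_i}\cdot\frac{y^{w_i}-y}{1-y^{w_i}},\qquad0<y<1.
\end{equation}
Computing the integrals shows that \eqref{qh} is exactly the case of equality in \eqref{main} for $\chi(s)=y^s$. A compactly supported measure is determined by its Laplace transform, so equality holds for all $\chi$. This completes the proof of Theorems 1.2 and 1.3. \qed

\hd{3.5. Proof of Corollary 1.4.}

Put $a=1/(L+1)$.

i) Apply \eqref{main} with $w_i=a$ and $\chi(s)=(1-na/2-s)_+$, and use Jensen's inequality on the left. Since $na/2\geq a$,
$$\frac{\widetilde p_g(f)}\mu\leq(1-a)\int_{[0,1]^n}(1-x_1-\dots-x_n)_+\,dx=\frac{1-a}{(n+1)!}.$$
If $\m^{\mu-1}\subset J$, then $L\leq\mu-1$, so $a\geq1/\mu$ and i) follows. Otherwise all the nonzero $\m$-adic graded pieces of $\C[[z]]/J$ have dimension one. Then the Hessian has corank at most one, and $f$ is of type $A_\mu$, with $\alpha_j=\frac{n-1}2+\frac j{\mu+1}$. For $n\geq3$ this gives $\widetilde p_g=0$. For $n=2$ it gives $\widetilde p_g=\frac{\mu-1}8$ if $\mu$ is odd, and $\widetilde p_g=\frac{\mu^2}{8(\mu+1)}$ if $\mu$ is even. Both values are at most $\frac{\mu-1}6$.

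ii) Taking $w_i=a$ and $\chi(s)=(s-n(1-a)/2)^2$ in \eqref{main}, we get
$$\Var(f)+\frac{na^2}{12}\leq\frac{n(1-a)^2}{12},$$
which is the stated bound. The difference of the two sides of \eqref{main} for $\chi(s)=(s-r)_+$ is a nonnegative continuous function of $r$. Its integral is half the difference in the last inequality. So if equality holds, the two measures in \eqref{main} coincide, and \eqref{qh} holds with $w_i=a$. Letting $y\to0$ gives
$$\frac{\#\{j:\alpha_j=\alpha_1\}}\mu=L^{-n},$$
and hence $\mu\geq L^n$.

Let $m$ be the multiplicity of $f$ and $\varphi=\log|df|$. Since $\varphi\geq L\log|z|-O(1)$, the comparison theorem for Lelong numbers \cite{Dem93} gives
$$\mu=e_n(\varphi)\leq L^{n-1}e_1(\varphi)=L^{n-1}(m-1).$$
So $L\leq m-1$. Thus $|df|\geq c|z|^{m-1}$, and the initial form of $f$ has an isolated critical point. Conversely, in that case $L=m-1$ and $f$ has the same spectrum as its initial form. Equality then holds by Section 3.4.

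iii) We may assume that $0<r<n$. By the Brunn-Minkowski inequality, $F_n^{1/n}$ is concave on $[0,+\infty)$. So there is $b>0$ with $F_n(s)\leq F_n(r)(1+b(s-r))_+^n$ for all $s$. With $h=1/(nb)$, Theorem 1.2 gives
$$hF_f(r)\leq\int_0^{r+h}F_f\leq\int_0^{r+h}F_n\leq F_n(r)\frac{(1+1/n)^{n+1}}{(n+1)b}=h\Big(1+\frac1n\Big)^nF_n(r).$$

iv) By Theorem 1.2, $\Delta(s)=\int_{-\infty}^s(F_n-F_f)$ is nonnegative. It vanishes outside $[0,n]$, and
$$2\int_{\mathbb R}\Delta=\frac n{12}-\Var(f).$$
The function $F_n$ is $1$-Lipschitz and $F_f$ is nondecreasing. If $F_n(r)-F_f(r)=\varepsilon>0$, it follows that $\Delta(s)\geq(s-r+\varepsilon)^2/2$ on $[r-\varepsilon,r]$. If $F_n(r)-F_f(r)=-\varepsilon<0$, it follows that $\Delta(s)\geq(r+\varepsilon-s)^2/2$ on $[r,r+\varepsilon]$. In both cases $\int\Delta\geq\varepsilon^3/6$, which proves the estimate. Conversely, weak convergence of probability measures on $[0,n]$ implies convergence of their variances. \qed

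\end{document}
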